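# Finding Almost Longest Paths and Cycles in Planar Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider planar graphs with non-negative edge weights and ask for a simple path or cycle of maximum weight. We show that both problems have a polynomial-time approximation scheme: a deterministic algorithm finds a solution of at least $1-\varepsilon$ times the optimal weight in $n^{O(1/\varepsilon)}$ time. In general graphs no constant factor can be achieved unless $\mathrm P=\mathrm{NP}$. For planar graphs we know of no earlier constant-factor approximation, even when the graph is unweighted and Hamiltonian. By duality, we also obtain an approximation scheme for splitting a planar graph into two connected subgraphs with maximum weight between them. The main tool is a way to reconnect a solution inside a few spare layers of the graph.

## 1 Introduction

Finding a longest path or a longest cycle is one of the basic problems of graph algorithms. Both contain the Hamiltonian problems as special cases, and both are NP-hard in planar graphs [13]. Many NP-hard problems become easy to approximate in planar graphs. In this paper we settle whether these two are among them.

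### 1.1 Approximating long paths

In general graphs very little can be guaranteed. If the optimum has length $\ell$, one can find a path of length $\exp(\Omega(\sqrt{\log \ell}))$ in polynomial time [11], improving on [4, 10]. Karger, Motwani and Ramkumar [16] ruled out every constant factor unless $\mathrm P=\mathrm{NP}$. Bazgan, Santha and Tuza [3] extended this to cubic Hamiltonian graphs.

For planar graphs, the problem can be solved exactly in $2^{O(\sqrt n)}$ time [8], and every 3-connected planar graph has a cycle of length $\Omega(n^{\log_3 2})$ [7]. To our knowledge, neither a constant-factor approximation nor APX-hardness was known.

The standard techniques do not apply directly. Baker's method [2] deletes a light set of edges so that the treewidth becomes small, but deleting one edge can ruin a path. Klein's method for the travelling salesman problem [17] repairs a tour by traversing some edges twice, which a simple path may not do.

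### 1.2 Two colors and spare layers

A cycle in a plane graph colors the faces red and blue so that both color classes are connected. Gray, Kammer, Löffler and Silveira [14] studied such colorings in their work on imprecise terrains. In their proof that Planar 2-Disjoint Connected Subgraphs is NP-hard, they show that connectivity can be repaired in spare layers [14, Section 5.4]. If every component of a two-colored triangulation reaches the outer face, then two additional uncolored layers suffice to connect all red components and all blue components at once.

We turn this idea into an algorithm. The layers that Baker's method would delete become spare layers, in which the solution is reconnected on both sides. In [14] the layers are built for the purpose, and each is at least as long as the outer face. We have to use the layers that the input provides, and these may shrink or branch.

The closest earlier result on this difficulty is by Gahlawat, Rathod and Zehavi [12]. They show that a cycle through $k$ terminals can avoid a vertex that is separated from the terminals by $O(\log k)$ nested cycles. Our Lemma 7 is a form of their result. We also need to preserve the solution on *both* sides of the layers, in many branching regions at once. Like the work on irrelevant vertices [1, 12], we analyze a solution that uses as few edges outside the layers as possible.

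### 1.3 Results

In Section 2 we prove an inequality that limits how often such a solution meets a family of disjoint cycles.

In Section 3 we use it to construct $O(\varepsilon^{-1}\log n)$ subgraphs, each of treewidth $O(\varepsilon^{-1}\log n)$. For every choice of weights, one of them contains an almost optimal solution.

In Section 4 we obtain a $(1-\varepsilon)$-approximation in $n^{O(1/\varepsilon)}$ time for the heaviest cycle, the heaviest path, and the heaviest path between two given vertices. We then transfer the result to partitions into two connected subgraphs.

Throughout, $G$ is a simple plane graph with $n\ge3$ vertices, and $\log$ has base 2.

## 2 Rerouting along spare cycles

Let $\mathcal C$ be a family of pairwise vertex-disjoint cycles of $G$. Edges on these cycles are *free*, and all other edges are *costly*. Let $S$ be a non-empty set of *protected* edges.

### 2.1 Tours, strands and links

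We treat cycles and paths together.

- In the cycle case, a *tour* is a cycle of $G$ that contains $S$.
- In the path case, we fix two vertices $s,t$, each incident to a protected edge. A *tour* is an $s$–$t$ path that contains $S$, closed up by a *virtual edge* $ts$. The virtual edge is not drawn in the plane.

Assume that a tour exists. Let $P$ be a tour with the fewest costly edges, and give it an orientation.

Deleting the protected edges and the virtual edge from $P$ leaves disjoint paths, possibly single vertices. We call them *strands*. Each end of a strand is an endpoint of a protected edge.

A cycle $C\in\mathcal C$ is *spare* if it has no protected edge. A *junction* of a spare cycle $C$ is a connected component of the graph $P\cap C$. It is a subpath of one strand. If $C$ has at least two junctions, the paths of $C$ between consecutive junctions are its *links*. A link has no edge and no interior vertex on $P$. For junctions $a,a'$ on the same strand, we write $a<a'$ if $a$ comes first.

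**Observation 1.** *Contract every junction to a vertex. Then no cycle made of links and edges of $P$ can contain $S$ and the virtual edge (if any), and yet omit the piece of a strand between two junctions.*

**Proof:** Expanding the junctions would give a tour with no new costly edge. The omitted piece begins with an edge that leaves a cycle of $\mathcal C$. This edge is costly, because the cycles are disjoint. So the new tour has fewer costly edges than $P$. ⊠

### 2.2 Three ways to reroute

A *triple* $(\alpha;\{\beta,\gamma\})$ consists of three distinct strands. It *occurs* on a spare cycle if the cycle has a junction on $\alpha$ whose two links lead to $\beta$ and $\gamma$.

**Lemma 1.**

*(a) No link has both ends on the same strand.*

*(b) There are no links $ab$ and $a'b'$ with $a<a'$ on one strand and $b<b'$ on another.*

*(c) Every triple occurs on at most two spare cycles.*

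**Proof:** In each case we contradict Observation 1.

(a) Replace the piece of the strand between the two junctions by the link.

(b) The tour visits $a,a',b,b'$ in this order. Follow $P$ from $b'$ to $a$, take the link to $b$, follow $P$ backwards to $a'$, and take the link to $b'$. This cycle omits only the pieces from $a$ to $a'$ and from $b$ to $b'$.

(c) Suppose that $(\alpha;\{\beta,\gamma\})$ occurs on three cycles. For $i=1,2,3$, let $a_ib_i$ and $a_ic_i$ be the links on the $i$th cycle, with $a_i$ on $\alpha$, $b_i$ on $\beta$ and $c_i$ on $\gamma$. The nine junctions are distinct. Number the cycles so that $a_1<a_2<a_3$, and name the strands so that $P$ visits $\alpha,\beta,\gamma$ in this cyclic order. By (b), $P$ visits the junctions in the order

$$a_1,\ a_2,\ a_3,\ b_3,\ b_2,\ b_1,\ c_3,\ c_2,\ c_1 .$$

Write $\to$ for a link and $\leadsto$ for following $P$ forwards. Then

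$$a_1\to b_1\leadsto c_3\to a_3\leadsto b_3\leadsto b_2\to a_2\to c_2\leadsto c_1\leadsto a_1$$

is a cycle. It omits only the pieces from $a_1$ to $a_2$, from $a_2$ to $a_3$, from $b_2$ to $b_1$, and from $c_3$ to $c_2$. All of these lie within strands. ⊠

When $P$ is a cycle of $G$, the move in (c) recolors the strips between three neighboring strands while keeping both colors connected. It is our counterpart of the repair in [14].

### 2.3 Counting strands

A spare cycle is *crowded* if it meets at least three strands, and *quiet* otherwise. The *load* $\lambda(C)$ of a crowded cycle is the number of strands it meets. A quiet cycle has load $0$.

**Lemma 2.** *A quiet cycle has at most one junction on each strand.*

**Proof:** Otherwise, by Lemma 1(a), its junctions alternate between two strands $\alpha$ and $\beta$, with at least two on each. Let $a$ be its first junction on $\alpha$. The two links at $a$ lead to junctions $b<b'$ on $\beta$. The other link at $b'$ leads to a junction $a'>a$. The links $ab$ and $a'b'$ contradict Lemma 1(b). ⊠

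**Lemma 3.** *Let $\mathcal D$ be any family of spare cycles, and let $N$ be the number of strands that meet at least one of them. Then*

$$\sum_{C\in\mathcal D}\lambda(C)\le 108\,N .$$

**Proof:** Let $\Gamma$ be the simple graph on these $N$ strands in which two strands are adjacent if a link of a cycle in $\mathcal D$ joins them. It is a minor of $G$, so it has at most $3N$ edges.

Fix a strand $\alpha$. Let $\Gamma_\alpha$ be the simple graph on the neighbors of $\alpha$ in which $\beta$ and $\gamma$ are adjacent if $(\alpha;\{\beta,\gamma\})$ occurs on a cycle in $\mathcal D$. Each such edge is realized by a junction on $\alpha$ together with its two links. These paths have pairwise disjoint interiors, which avoid all strands other than $\alpha$. So $\Gamma_\alpha$ is also a minor of $G$, and it has at most $3\deg_\Gamma(\alpha)$ edges. Summing over $\alpha$, at most $18N$ different triples occur.

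Now let $C\in\mathcal D$ be crowded, and let $\alpha$ be a strand that meets it. Start at a junction on $\alpha$ and walk along $C$ until a third strand appears for the first time. By Lemma 1(a), the junctions before that point alternate between $\alpha$ and one other strand. So the last three junctions give a triple that involves $\alpha$. Hence at least $\lambda(C)/3$ different triples occur on $C$. By Lemma 1(c), the total load is at most $3\cdot2\cdot18N$. ⊠

## 3 Thinning a planar graph

We now choose $\mathcal C$ and construct the subgraphs of small treewidth. Nothing in the construction depends on the weights.

### 3.1 A family of nested cycles

Layer $1$ consists of the vertices on the outer face. Layer $i+1$ consists of the vertices on the outer face once layers $1,\dots,i$ are deleted. The subgraph induced by layer $i$ is outerplane, so each of its bounded faces is bounded by a cycle. We call such a cycle a *room* of level $i$.

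The vertices in layers beyond $i$ are exactly those strictly inside the rooms of level $i$. Hence every room of level $i+1$ lies strictly inside a unique room of level $i$, its *parent*. The parent of a room of level $1$ is the whole plane.

A room is *heavy* if it strictly contains more than half of the vertices that its parent strictly contains. We let $\mathcal C$ be the family of heavy rooms.

**Observation 2.** *The cycles of $\mathcal C$ are pairwise vertex-disjoint. Every vertex lies strictly inside at most $\log n$ rooms that are not heavy.*

**Proof:** Rooms of different levels lie in different layers. Heavy rooms of the same level have different parents, so they lie in disjoint open disks. For the second claim, every room that is not heavy at least halves the number of vertices inside. ⊠

A cycle *encloses* everything in its closed disk, including itself. Its *size* is the number of vertices it encloses. The *depth* of an edge, or of a cycle of $\mathcal C$, is the number of cycles of $\mathcal C$ that enclose it. Two cycles of $\mathcal C$ of equal depth have disjoint closed disks.

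### 3.2 Choosing the edges to keep

Fix $0<\varepsilon<1$, and set

$$\kappa=109,\qquad \theta=1-1/\kappa,\qquad L=6\kappa+1,\qquad K=7\kappa,$$

$$R=L+\lceil\kappa\ln n\rceil,\qquad p=\lceil(2R+1+6K\log n)/\varepsilon\rceil .$$

Thus $p=O(\varepsilon^{-1}\log n)$ and $p>2R$.

An integer $a$ is *bad* for an edge $e$ if at least one of the following holds.

1. The depth of $e$ lies between $a-R$ and $a+R$.
2. For some $d\ge1$, the edge $e$ is enclosed by cycles of $\mathcal C$ of depths $a-d$ and $a+d$, and the size of the first is more than $2^{d/K}$ times the size of the second.

For an *offset* $r\in\{0,\dots,p-1\}$, the *cut depths* are $r+p,\ r+2p,\dots$. An edge *survives* if no cut depth is bad for it. Let $S_r$ be the set of surviving edges.

**Lemma 4.** *Every edge belongs to $S_r$ for at least $(1-\varepsilon)p$ offsets $r$.*

**Proof:** Condition 1 makes $2R+1$ integers bad. For condition 2 we use the covering argument behind the Hardy–Littlewood maximal inequality.

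Take an inclusion-minimal family of witnessing intervals $[a-d,a+d]$ that covers all integers satisfying condition 2. No point lies in three of these intervals. Over each of them, the logarithm of the size of the enclosing cycle drops by more than $d/K$. Over all depths it drops by at most $\log n$. So the values $d$ in the family sum to at most $2K\log n$, and the intervals contain at most $\sum(2d+1)\le 6K\log n$ integers.

In total at most $\varepsilon p$ integers are bad, and each of them rules out at most one offset. ⊠

Fix an offset $r$. A cycle of $\mathcal C$ is *live* if it encloses a surviving edge, and *dead* otherwise. A *gate* is a live cycle whose depth is a cut depth. For a gate $D$ of depth $a$ and for $0\le d\le R$, let $Y_d$ be the cycle of depth $a-d$ that encloses $D$.

**Lemma 5.** *Every surviving edge enclosed by $Y_d$ has depth greater than $a+R$. Moreover, $Y_d$ encloses at most $2^{d/K}$ live cycles of depth $a+d$.*

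**Proof:** Such an edge has depth at least $a-R$, so the first claim follows from condition 1. By condition 2, each live cycle of depth $a+d$ inside $Y_d$ has at least $2^{-d/K}$ times the size of $Y_d$. These cycles enclose disjoint vertex sets. ⊠

Since $L<K$, the cycle $Y_L$ encloses exactly one live cycle of depth $a+L$. That cycle encloses every surviving edge that $Y_L$ encloses. Hence $Y_L$ encloses exactly one live cycle of each depth from $a-L$ to $a+L$. We call these nested cycles the *collar* of $D$, and we write $D'$ for the one of depth $a+1$.

The open annuli spanned by the collars of different gates are disjoint. Indeed, two gates of the same depth have different cycles $Y_L$. And since $p>2L$, the collar of a deeper gate lies inside the innermost collar cycle of its enclosing gate at depth $a$.

### 3.3 Seals and gates

The subgraph $G_r$ is obtained from $G$ in two steps.

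1. For every dead cycle whose depth is a cut depth $a$, *seal* each cycle of depth $a+R$ that it encloses. That is, delete all vertices and edges in the open disk of that cycle.
2. For every gate $D$, choose as many vertex-disjoint paths from $D$ to $D'$ as possible, but at most two, in the graph left by step 1. Each path meets $D\cup D'$ only in its ends. The ends on $D$ are the *ports* of $D$. Delete every edge that is drawn inside $D$ and has an endpoint on $D$, except for the first edges of the chosen paths.

Both steps take polynomial time.

**Lemma 6.** *The graph $G_r$ has treewidth $O(p)$.*

**Proof:** The *piece* of a gate $D$ is the subgraph of $G_r$ induced by the vertices that lie strictly inside $D$, but not strictly inside a deeper gate. The *outer piece* is induced by the vertices that lie strictly inside no gate. The pieces partition the vertices of $G_r$.

Let $D$ have depth $a$. No vertex of its piece lies strictly inside a cycle of depth $a+p+R$, because such a cycle is either sealed or enclosed by a gate of depth $a+p$. Likewise, no vertex of the outer piece lies strictly inside a cycle of depth $r+p+R$. By Observation 2, each piece therefore lies in $k$ consecutive layers, for some $k\le 2p+R+\log n+1$.

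So every vertex of a piece can be joined to the outer face of the piece by a curve that meets the drawing only in vertices, at most $k$ of them. Each gate that belongs to the piece bounds a face of it. If that gate has two ports, draw an edge between them in this face. A curve that crosses a new edge can be diverted through a port. The enlarged piece is thus $2k$-outerplanar, and has treewidth at most $6k$ [5].

Take a tree decomposition of every enlarged piece. For each gate $D$, add its ports to all bags for the piece of $D$. Attach this decomposition to a bag that contains the ports in the decomposition of the surrounding piece. Every edge of $G_r$ between the open disk of $D$ and the rest of the graph ends at a port of $D$. The result is therefore a tree decomposition of $G_r$ of width at most $6k+2$. ⊠

### 3.4 Tours in the thinned graph

Let $S\subseteq S_r$ be a non-empty set of protected edges for which a tour exists. As in Section 2, let $P$ be a tour with the fewest costly edges.

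Dead cycles are spare. By condition 1, so is every cycle of $\mathcal C$ whose depth is within $R$ of a cut depth. The total load of any family of spare cycles is at most $n$, since the cycles are disjoint and so are the strands.

**Lemma 7.** *The tour $P$ does not enter the open disk of a sealed cycle.*

**Proof:** Let $C_R$ be sealed. Let $C_0,\dots,C_R$ be the nested cycles of consecutive depths that enclose it, where $C_0$ is dead. No end of a strand lies strictly inside $C_0$. Hence, for $j\ge1$, every strand that meets one of $C_j,\dots,C_R$ also meets $C_{j-1}$.

Suppose that all these cycles are crowded, and put $M_j=\sum_{i=j}^R\lambda(C_i)$. Lemma 3 gives $M_j\le108(M_{j-1}-M_j)$, that is, $M_j\le\theta M_{j-1}$. Then $M_R\le\theta^Rn\le1$, which contradicts that $C_R$ is crowded.

So some $C_j$ is quiet. A strand that entered its open disk would have to leave it again, and would have two junctions on $C_j$. Lemma 2 excludes this. ⊠

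**Lemma 8.** *The collar of every gate $D$ has a quiet cycle strictly outside $D$ and a quiet cycle strictly inside $D'$.*

**Proof:** Let $D$ have depth $a$. For $0\le d\le R$, let $\mathcal B_d$ be the family of live cycles that are enclosed by $Y_d$ and have depth at most $a+d$. All of them are spare. Let $M_d$ be their total load.

For $d\ge1$, let $\partial_d$ consist of $Y_d$ and the cycles of depth $a+d$ in $\mathcal B_d$. Then $\partial_d\subseteq\mathcal B_d\setminus\mathcal B_{d-1}$. By Lemma 5, $|\partial_d|\le2\cdot2^{d/K}$.

We claim that every strand that meets a cycle of $\mathcal B_{d-1}$ also meets a cycle of $\partial_d$. Such a strand has a vertex $v$ strictly inside $Y_d$ and outside all cycles of depth $a+d$. It ends at an endpoint of a surviving edge $e$. There are two cases.

- If $Y_d$ does not enclose $e$, the strand meets $Y_d$ on its way from $v$ to $e$.
- Otherwise, by Lemma 5, $e$ is enclosed by a live cycle of depth $a+d$, and the strand meets that cycle.

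This proves the claim. A spare cycle $C$ meets at most $\lambda(C)+2$ strands. So Lemma 3, applied to $\mathcal B_{d-1}$, gives

$$M_{d-1}\le108\left(M_d-M_{d-1}+4\cdot2^{d/K}\right),\qquad\text{that is,}\qquad M_{d-1}\le\theta\left(M_d+4\cdot2^{d/K}\right).$$

We apply this for $d=L+1,\dots,R$. We have $M_R\le n$, $\ \theta^{R-L}\le1/n$, $\ 2^{L/K}<2$ and $\theta\,2^{1/K}\le e^{-1/(2\kappa)}$. Therefore

$$M_L\le\theta^{R-L}n+4\cdot2^{L/K}\sum_{i\ge1}\left(\theta\,2^{1/K}\right)^i\le1+16\kappa .$$

The family $\mathcal B_L$ is the collar of $D$. A crowded cycle has load at least $3$, so fewer than $6\kappa$ cycles of the collar are crowded. But the collar has $6\kappa+1$ cycles strictly outside $D$ and $6\kappa$ cycles strictly inside $D'$. ⊠

**Lemma 9.** *The graph $G_r$ contains a tour.*

**Proof:** By Lemma 7, step 1 deletes nothing from $P$. We change $P$ at each gate $D$ so that it also avoids the edges deleted in step 2. The change takes place in the closed annulus $A$ between $D$ and $D'$. Collars are disjoint, so the gates can be treated independently.

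Let $U$ be the open annulus between the two quiet cycles of Lemma 8. It contains $A$, and it contains no protected edge and no end of a strand. A *passage* is a subpath of $P$ whose ends lie on the boundary of $U$ and whose interior lies in $U$. Every point of $P$ in $U$ lies on a passage, and each passage lies in one strand.

By Lemma 2, a strand has at most one junction on each of the two quiet cycles. Since a strand is a path, it contains at most one passage, and that passage joins the two cycles. A quiet cycle meets at most two strands, so there are at most two passages. If there is none, nothing needs to change.

Traverse each passage from the outside inwards. Its *middle part* runs from its first vertex on $D$ to its last vertex on $D'$. The tour meets $A$ only in the middle parts. Each middle part contains a path from $D$ to $D'$, so step 2 chose at least as many paths as there are passages. Let $H$ be the union of $D$, $D'$ and the chosen paths. Then $H\subseteq G_r$, and $H$ lies in $A$.

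If there is one passage, then $H$ is connected. We replace the middle part by a path in $H$ with the same ends.

If there are two passages, let their middle parts have ends $u,u'$ on $D$ and $v,v'$ on $D'$. Now $H$ is 2-connected. By Menger's theorem it contains two disjoint paths from $\{u,u'\}$ to $\{v,v'\}$, and we substitute them for the middle parts.

The new paths may pair the ends differently, but this does no harm. Removing the middle parts splits $P$ into two paths, at least one of which avoids the virtual edge. That path cannot cross $A$, so its ends are $u,u'$ or $v,v'$. The other path has the remaining two ends. Either pairing thus gives a single cycle.

No protected edge has been removed. Within $A$, the new tour uses only edges of $H$. ⊠

We summarize Lemmas 4, 6 and 9, taking for $S$ the surviving edges of a given path or cycle.

**Theorem 1.** *Given a planar graph $G$ with $n$ vertices and $0<\varepsilon<1$, one can compute $p=O(\varepsilon^{-1}\log n)$ subgraphs $G_r$ and edge sets $S_r\subseteq E(G)$, in time polynomial in $n$ and $1/\varepsilon$, with the following properties.*

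1. *Every $G_r$ has treewidth $O(p)$.*
2. *Every edge of $G$ belongs to at least $(1-\varepsilon)p$ of the sets $S_r$.*
3. *If a cycle $W$ of $G$ has an edge in $S_r$, then some cycle of $G_r$ contains $E(W)\cap S_r$.*
4. *If the first and last edges of a path $W$ of $G$ are in $S_r$, then some path of $G_r$ with the same ends contains $E(W)\cap S_r$.*

## 4 Finding long paths and cycles

### 4.1 The approximation scheme

We use the following known result [8]; see also [6].

> In an edge-weighted planar graph of treewidth $k$, a heaviest cycle, or a heaviest path with two given ends, can be found in $2^{O(k)}n^{O(1)}$ time.

The dynamic program runs over a sphere-cut decomposition. A partial solution is a set of disjoint paths inside a closed curve through $O(k)$ vertices, so only $2^{O(k)}$ non-crossing patterns of ends arise. Prescribing the ends of a path adds at most two unmatched ends to a pattern.

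**Algorithm.** Apply Theorem 1 with $\varepsilon/3$ in place of $\varepsilon$. Solve the problem exactly in every $G_r$, and return the heaviest solution found. For a path with free ends, try all pairs of ends. If no solution of positive weight is found, return any feasible solution of $G$.

**Correctness.** Let $w$ be the weight function and let $W$ be an optimal solution. We may assume $w(W)>0$. Choose $r$ uniformly at random.

If $W$ is a cycle, the expected weight of $E(W)\cap S_r$ is at least $(1-\varepsilon/3)\,w(W)$. Some offset achieves this value. For that offset $G_r$ contains a cycle that is at least as heavy, because the weights are non-negative.

If $W$ is a path, call an edge $e$ of $W$ *kept* if $S_r$ contains $e$ and also the first and last edges of $W$. Each edge is kept with probability at least $1-\varepsilon$. So for some offset the kept edges have weight at least $(1-\varepsilon)\,w(W)$. By Theorem 1, they lie on a path of $G_r$ with the same ends as $W$.

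**Running time.** Each call to the exact algorithm takes $2^{O(\varepsilon^{-1}\log n)}n^{O(1)}=n^{O(1/\varepsilon)}$ time. There are $O(n^2p)$ calls. As usual, we count arithmetic operations on weights at unit cost.

**Theorem 2.** *In a planar graph with $n$ vertices and non-negative edge weights, the heaviest cycle, the heaviest path, and the heaviest path between two given vertices can each be approximated within a factor of $1-\varepsilon$ in $n^{O(1/\varepsilon)}$ deterministic time.*

In particular, in a Hamiltonian planar graph one can find a cycle through at least $(1-\varepsilon)n$ vertices in polynomial time, for every fixed $\varepsilon>0$.

### 4.2 Splitting a graph into two connected parts

The Largest Bond problem asks for a red–blue coloring of the vertices of a connected graph in which both colors induce non-empty connected subgraphs. The goal is to maximize the weight of the edges between the colors.

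This problem is NP-hard in planar graphs, and has no constant-factor approximation in general graphs unless $\mathrm P=\mathrm{NP}$ [9]. An approximation scheme for planar graphs was known for the variant in which only one color has to be connected [15].

The edge sets of such cuts are exactly the cycles of the dual graph. We can make the dual simple by subdividing its edges and giving the new edges weight zero. Theorem 2 then applies.

**Corollary 1.** *Largest Bond in planar graphs with non-negative edge weights can be approximated within a factor of $1-\varepsilon$ in $n^{O(1/\varepsilon)}$ time.*

## 5 Discussion

Planarity changes the approximability of longest paths and cycles completely. No constant factor is possible in general graphs unless $\mathrm P=\mathrm{NP}$, while in planar graphs every factor below $1$ can be reached in polynomial time. The reason is that a solution can be reconnected inside a logarithmic number of spare layers. Such layers can be placed so that each edge is given up with small probability.

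The result is theoretical. The constant in the exponent is very large, and we have not tried to reduce it. A fully polynomial scheme would decide Hamiltonicity of planar graphs, but we do not know whether a running time of $f(\varepsilon)\,n^{O(1)}$ is possible.

Two further questions remain. Lemma 3 uses planarity only through the sparsity of minors, so the scheme may extend to graphs of bounded genus or to other minor-closed classes. Our rerouting, on the other hand, needs to traverse the layers in both directions, so directed planar graphs will require a different idea.
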